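\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}

\newcommand{\empha}[1]{\textbf{\emph{#1}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}
\title{The Brauer--Manin Obstruction for Rationally Connected
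Varieties over Function Fields of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be an algebraic extension of $\bF_p$ and let $X$ be a smooth
projective separably rationally connected variety over the function
field $K$ of a $k$-curve. We make no assumption on the models or the
reductions of $X$. We prove: (1) for $k$ infinite, $X(K)$ is dense in
the Brauer--Manin set, provided that $p$ does not divide the torsion
order of $X$ or that $k$ has no extension of degree $p$; (2) for $k$
finite, a family of local zero-cycles orthogonal to the Brauer group
is, after multiplication by a power of $p$, rationally equivalent at
every place to one global zero-cycle; (3) for $k$ finite, a point of
the Brauer--Manin set is approximated by rational points over all large
constant extensions of degree divisible by a suitable power of $p$. The
powers of $p$ are not needed if $p$ does not divide the torsion order.
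\end{abstract}

\tableofcontents

\

\noindent{\bf Convention.} A \empha{variety} is a geometrically
integral separated scheme of finite type over a field. We write SRC for
``separably rationally connected'', and $A_0$ for the Chow group of
zero-cycles of degree $0$. Cohomology with coefficients in $\mu_n$ is
flat cohomology.

\section{Introduction}

Let $k$ be an algebraic extension of $\bF_p$, let $C$ be a smooth
projective geometrically connected $k$-curve, and put $K=k(C)$. For a
smooth projective $K$-variety $X$, the \empha{Brauer--Manin set}
$X(\mathbf A)^{\Br}$ consists of the points $(x_v)\in\prod_vX(K_v)$
such that, for each $A\in\Br(X)$, the classes $A(x_v)\in\Br(K_v)$ all
come from one element of $\Br(K)$. It is closed and contains $X(K)$.
For $k$ finite the condition says that
$\sum_v\mathrm{inv}_vA(x_v)=0$. In this form it makes sense for a
family of local zero-cycles, which is then called \empha{orthogonal to
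$\Br(X)$}.

We study the following problem.

\begin{prob}\label{prob}
Let $k$, $C$, $K$ be as above and let $X$ be a smooth projective SRC
$K$-variety of positive dimension.

(BM) (Rational points) Is $X(K)$ dense in $X(\mathbf A)^{\Br}$?

(ZC) (Zero-cycles) For $k$ finite, does each element of
$\prod_v\CH_0(X_{K_v})$ orthogonal to $\Br(X)$ come from $\CH_0(X)$?
\end{prob}

These are function field forms of conjectures of Colliot-Th\'el\`ene,
Sansuc, Kato and Saito (see \cite{CT}, \cite{Wi}). Question (BM) asks
both for the existence of a rational point and for approximation at all
places.

Over an algebraically closed constant field there is no Brauer
condition. Rational points exist by Graber, Harris and Starr \cite{GHS}
and de Jong and Starr \cite{dJS}. Hassett and Tschinkel \cite{HT}
obtained approximation at the places of good reduction and conjectured
it at the others. Analytic approximation theorems over $\mathbb C$ have
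recently appeared (\cite{DGX}, \cite{Wu}), and a proof of the
conjecture in general has been announced by Starr and Tian (see
\cite{CaT}). For $k$ infinite and algebraic over $\bF_p$, Hu
(\cite{Hu}, Theorem~1) proved approximation at the places of good
reduction, assuming a rational point and a smooth projective model.

For $k$ finite, Tian \cite{Ti} proved the local-global principle for
zero-cycles on geometrically rational surfaces, building on his work
with Koll\'ar \cite{KT}. In arbitrary dimension the closest result is
due to Tian and Xu (\cite{TX}, Theorem~1.4). They assume that $X$ has a
smooth projective model over $k$, and for $\ell\ne p$ they approximate
the classes of the local zero-cycles in \'etale cohomology modulo
$\ell^r$. Such a model is not known to exist in general.

The \empha{torsion order} $N(X)$ is the least positive integer that
kills $A_0(X_F)$ for all fields $F\supseteq\overline K$. It is $1$ for
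geometrically rational varieties, and it is prime to $p$ for Fano
complete intersections of hypersurfaces of degrees less than $p$
(\cite{CL}). Here are our results.

\begin{thm}\label{thm1}
In the situation of Problem~$\ref{prob}$, let $k$ be infinite. Suppose
that $p\nmid N(X)$ or that $k$ has no extension of degree $p$.

Then $X(K)$ is dense in $X(\mathbf A)^{\Br}$.
\end{thm}

\begin{thm}\label{thm2}
In the situation of Problem~$\ref{prob}$, let $k$ be finite, and let
$(z_v)\in\prod_v\CH_0(X_{K_v})$ be orthogonal to $\Br(X)$.

Then there are a power $e$ of $p$ and a class $z\in\CH_0(X)$ such that
$z=ez_v$ in $\CH_0(X_{K_v})$ for every place $v$. If $p\nmid N(X)$, one
can take $e=1$.
\end{thm}

\begin{thm}\label{thm3}
In the situation of Problem~$\ref{prob}$, let $k=\bF_q$ and fix a
projective embedding of $X$. Let $(x_v)\in X(\mathbf A)^{\Br}$, let $S$
be a finite set of places and let $j\ge1$.

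Then there is a power $e$ of $p$ such that, for all large $m$, some
point of $X(\bF_{q^{em}}(C))$ agrees with $x_v$ to order $j$ at every
place above each $v\in S$. If $p\nmid N(X)$, one can take $e=1$.
\end{thm}

Two things are not proved here. We do not settle the $p$-primary part
when $p$ divides $N(X)$, and we do not answer (BM) over a fixed finite
field.

As in \cite{KS} and \cite{Hu}, the aim is to find a geometrically
irreducible family of sections with the required jets. The main new
step is Theorem~\ref{thmgeo}~(ii): two sections over $\overline k$ that
are close enough at the bad places can be deformed into each other,
staying close there, if rational curves may be added and removed in the
\emph{good} fibers. We prove this first on a finite cover of $C$, and
then degenerate the cover to a union of copies of $C$. A section and
its Frobenius conjugate therefore differ by a curve class on
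$X_{\overline K}$. Theorems of Tian and Xu show that cohomology detects
this class, and the Brauer--Manin condition makes it vanish.

The idea of degenerating a cover comes from \cite{GHS} and \cite{dJS}.
The passage from local to global deformations in \S\ref{secdesc} is
modelled on Roth and Starr \cite{RS}. Proposition~\ref{propalg} is a
genus $0$ counterpart of the main theorem of \cite{KT}; over
$\mathbb C$, compare \cite{Be}. The reduction of zero-cycles to points
follows Liang \cite{Li}. Theorem~\ref{thmgeo}~(i) is a case of the
result announced by Starr and Tian. We prove it because we need it.

\section{Review of Basic Notions}

\subsection{One-cycles and cohomology}

Let $X$ be as in Problem~\ref{prob}. Put $\overline X=X_{\overline K}$
and $\fg=\mathrm{Aut}(\overline K/K)$. We write $B_1$ for the group of
one-cycles modulo algebraic equivalence, and $B=B_1(\overline X)$. The
variety $\overline X$ is simply connected (\cite{Deb}), has no global
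$1$-forms (\cite{Kol}, IV.3.8), and has $H^1(\sO)=0$ (\cite{Go}). Hence
$\Pic(\overline X)=\Pic(X_{K^s})$, and numerically trivial line bundles
on $\overline X$ are trivial.

A class in $H^2(-,\mu_n)$ has a degree in $\bZ/n$ on each proper curve
over an algebraically closed field. In a family of nodal curves this
degree is locally constant, because \'etale locally on the base the
class comes from a line bundle.

\begin{thm}[Tian and Xu, \cite{TX}, Theorems 1.6, 1.7 and
Proposition 3.2]\label{thmTX}
Let $Y$ be a smooth projective SRC variety of positive dimension over
an algebraically closed field, and let $\ell$ be a prime invertible in
that field.

$(\mathrm i)$ A class in $H^2(Y,\mu_\ell)$ of degree $0$ on all
rational curves is zero.

$(\mathrm{ii})$ The degree map
$H^2(Y,\mu_{\ell^r})\to\Hom(B_1(Y),\bZ/\ell^r)$ is surjective.

$(\mathrm{iii})$ For each point $y$, the scheme of very free maps
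$\bP^1\to Y$ sending $0$ to $y$ has an irreducible component on which
evaluation at $\infty$ is smooth and surjective, with geometrically
integral generic fiber.
\end{thm}

As $Y$ is simply connected, (i) shows that the map in (ii) is
bijective.

\begin{lemma}\label{lemBS}
Some integer $N'>0$ kills $A_0(X_F)$ for all fields $F\supseteq K$.
There are divisors $D_i$ on $\overline X$ and classes $\gamma_i\in B$
such that
\begin{equation}\label{eqBS}
N(X)\,\beta=\sum_i(\beta\cdot D_i)\,\gamma_i\qquad\text{for all }\beta\in B.
\end{equation}
\end{lemma}
\begin{proof}
This is the argument of Bloch and Srinivas \cite{BS}. The group
$A_0(X_{K(X)})$ is torsion. So a multiple $N'\Delta$ of the diagonal is
rationally equivalent to $X\times y+Z$, where $y$ is a zero-cycle and
$Z$ does not dominate the first factor. This gives the first claim.
Over $\overline K$ we may take $N'=N(X)$. Write $Z=\sum n_iZ_i$ and
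move $\beta$ into general position. Then $X\times y$ sends $\beta$ to
$0$, and so does $Z_i$, unless its first projection is a divisor $D_i$.
In that case $Z_{i*}\beta$ is algebraically equivalent to
$\beta\cdot D_i$ times a general fiber of $Z_i\to D_i$.
\end{proof}

Thus $N(X)$ kills the numerically trivial classes. It follows that
$\beta\in B$ has torsion image in the group of coinvariants $B_\fg$ as
soon as it is orthogonal to $\Pic(X)$.

\begin{lemma}\label{lemalpha}
There are an integer $n$, classes
$\alpha_1,\dots,\alpha_r\in H^2(X,\mu_n)$ and a finite Galois extension
$K'/K$ with the following property. Let $L/K$ be a finite separable
extension linearly disjoint from $K'$, with absolute Galois group
$\fg_L$. Then a torsion element of $B_{\fg_L}$ on which all $\alpha_i$
have degree $0$ has $p$-power order. It is zero if $p\nmid N(X)$.
\end{lemma}
\begin{proof}
Let $B'$ be $B$ modulo its $p$-primary torsion, so that $B'=B$ if
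$p\nmid N(X)$. The torsion of $B'$ is killed by an integer $N_0$ prime
to $p$. It injects into $B/N_0$, which is finite by
Theorem~\ref{thmTX}. So $B'$ is finitely generated. Choose $K'$ whose
absolute Galois group acts trivially on $B'$; then
$B'_{\fg_L}=B'_\fg$. Let $n$ be the order of the torsion of $B'_\fg$ if
$p\nmid N(X)$, and the prime-to-$p$ part of this order otherwise. It
suffices to realize each of the finitely many maps
$\chi:B'_\fg\to\bZ/n$ by a class on $X$. We treat one prime at a time.

For $n$ prime to $p$, Theorem~\ref{thmTX} gives a class in
$H^2(\overline X,\mu_n)^\fg$. It comes from $X$ by the
Hochschild--Serre spectral sequence, since
$H^1(\overline X,\mu_n)=0$ and $H^3(K,\mu_n)=0$.

Let $n$ be a power of $p$ and $p\nmid N(X)$. By \eqref{eqBS}, $\chi$ is
intersection with
$N(X)^{-1}\sum\chi(\gamma_i)D_i\in\Pic(X_{K^s})/n$. Also by
\eqref{eqBS}, $N(X)E=\sum(\gamma_i\cdot E)D_i$ for each divisor class
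$E$. So this element is determined by $\chi$, and is invariant. Its
image in $H^2(X_{K^s},\mu_n)$ comes from $X$ because
$\mathrm{cd}_p\,\fg\le1$.
\end{proof}

\subsection{A family of very free curves}

We use two standard facts repeatedly. A connected smooth scheme over a
field is geometrically irreducible if a geometrically irreducible
scheme maps to it. A proper dominant morphism from an integral scheme
to a normal one, with geometrically connected generic fiber, has
geometrically connected fibers (Zariski's connectedness theorem). We
apply the latter to stable maps through their coarse moduli spaces.

\begin{lemma}\label{lemW}
Let $X$ be a smooth projective SRC variety of positive dimension over a
field $K$. The scheme of very free maps $\bP^1\to X$ has a
geometrically irreducible component $W$ such that:

$(\mathrm i)$ $\ev_0:W\to X$ is surjective;

$(\mathrm{ii})$ $(\ev_0,\ev_1):W\to X\times X$ has geometrically
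irreducible generic fiber;

$(\mathrm{iii})$ there is a dense open $X^\circ\subseteq X$ with
$X^\circ(F)\subseteq\ev_0(W(F))$ for every complete discretely valued
field $F\supseteq K$.
\end{lemma}
\begin{proof}
Let $W_y$ be given by Theorem~\ref{thmTX}~(iii) on $\overline X$. Let
$W_1$ be the component of the scheme of all very free maps that
contains it, and let $W_1,\dots,W_s$ be its Galois conjugates. Each
$\ev_0:W_j\to\overline X$ is smooth and surjective with geometrically
irreducible generic fiber.

Choose two separable closed points of the generic fiber of
$\bigcup W_j\to X$. Attach the corresponding curves to a constant map
from $\bP^1$ to the generic point of $X$. This gives a comb over
$K(X)$, which spreads out over a dense open $X^\circ$. Over
$\overline K$, the combs with constant handle and the same number of
teeth in each $W_j$ form an irreducible family of smooth points of the
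stack of stable maps. They lie on a unique component, which is Galois
stable. Let $W$ consist of the very free maps in it.

Such a comb exists at every point, and can be smoothed keeping that
point. This gives (i). Over $F$ the smoothing can be done by the
implicit function theorem, as in the proof of \cite{Kol2}, Theorem~1.4;
this gives (iii). For (ii), take the combs at $y$ with two teeth moving
in $W_y$ and the other teeth fixed, and mark the point $\infty$ on the
two moving teeth. Two-point evaluation is smooth at these combs, and on
this subfamily its generic fiber is geometrically irreducible.
\end{proof}

From now on $U$ is either a point or a dense open subset of $C$, and
$\cX\to U$ is smooth and projective with generic fiber $X$. We extend
$W$ to a component $\cW$ of the scheme of very free maps into fibers,
and shrink $U$ so that the smooth map $\ev_0:\cW\to\cX$ is surjective.
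A \empha{tooth} is a member of $\cW$. A \empha{tree} is any map from a
nodal curve of genus $0$ to a geometric fiber of $\cX$.

A \empha{bridge} is a member of the closure of $\cW$ in the space of
two-pointed stable maps to fibers. By Zariski's theorem, the bridges
joining two given points of a fiber form a nonempty connected proper
family. When the two points coincide, this family contains a contracted
component carrying both marks and a tooth.

\subsection{Bubbled sections}\label{secbub}

In this subsection the ground field $k$ is algebraically closed. Let
$H$ be a $k$-scheme of finite type or the stack $\overline M_g$, and
let $\cC\to H$ be a flat proper family of connected nodal curves. Let
$D$ be a closed subset of its smooth locus, finite over $H$, and let
$\cC\setminus D\to U$ be a morphism, dominant on each fiber. Let
$\cY\to\cC$ be smooth and separated, and equal to the pull-back of
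$\cX$ outside $D$. Write $T=T_{\cY/\cC}$.

\begin{defn}
A \empha{bubbled section} over $h\in H$ consists of a nodal curve
$\Gamma^+$ of the same arithmetic genus as $\cC_h$, a morphism
$\Gamma^+\to\cC_h$ that contracts some trees of rational curves to
points outside $D$ and is otherwise an isomorphism, and a lift
$f:\Gamma^+\to\cY$. Bubbled sections form an algebraic stack
$\fM\to H$. \empha{Equivalence} on a fiber $\fM_h$, written $\sim$, is
generated by lying in the same connected component and by attaching a
tree at a smooth point.
\end{defn}

When the curves are smooth, a \empha{family of sections} means a
variety $V\to H$ with a rational section $\cC_V\dashrightarrow\cY$
defined along $D$ and at the generic point of each fiber. If $V$ is a
smooth curve, semistable reduction turns it, after a finite base
change, into a family of bubbled sections. So on a fixed smooth curve,
equivalence of sections is generated by families over smooth connected
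curves.

We recall the deformation theory (cf. \cite{GHS}, \S2). If the nodes of
$\cC_h$ have local equations $xy=a_i$, the stack of contractions
$\Gamma^+\to\cC_h$ is locally smooth over
\[
H'=\Big\{\prod\nolimits_ju_{ij}=a_i\ \text{ for all }i\Big\}\longrightarrow H,
\]
where the $u_{ij}$ smooth the nodes of $\Gamma^+$ that separate the two
branches of the $i$-th node. The map $H'\to H$ is flat with reduced
fibers, and is an isomorphism if $\cC_h$ is smooth. The first order
deformations of the contraction relative to $H'$ map to the obstruction
space $H^1(\Gamma^+,f^*T)$. We call the bubbled section
\empha{unobstructed} if this map is onto. The condition is open, and
implies that $\fM$ is smooth over $H'$ at this point.

Attaching a tooth at a smooth point $c$ outside $D$ does not change
$H^1$. If the tooth has tangent vector $\xi$, then smoothing the new
node has as obstruction the class of the principal part $\xi/z$, where
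$z$ is a coordinate at $c$. The vectors $\xi$ span $T$, as teeth are
very free. By Serre duality, finitely many teeth make any bubbled
section unobstructed. Likewise, after adding teeth to a tree marked at
$c$, the deformations of the marked tree surject onto $H^1(f^*T(-c))$.
We call such a tree \empha{movable}; a tooth is an example. A movable
tree follows every deformation of its point of attachment, and
attaching it preserves unobstructedness.

\begin{lemma}\label{lemext}
Let $\fM'$ be $\fM$ or a fiber $\fM_h$. Let $c$ be a locally constant
function on the unobstructed points of $\fM'$, unchanged by attaching
movable trees. Then $c$ extends to a locally constant function on
$\fM'$, unchanged by attaching any tree.
\end{lemma}
\begin{proof}
Define $c(x)$ by attaching enough teeth to $x$. Two choices of teeth,
moved to distinct points, are compared through their union. Teeth
deform with $x$, so $c$ is locally constant. For $x$ with a tree
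attached, choose teeth that make $x$ unobstructed and the tree movable.
\end{proof}

For the rest of this subsection we consider two cases. In the first,
$H$ is a point, $\cC=C$ and $D=C\setminus U$. In the second, $U$ is a
point, $D=\emptyset$ and $H=\overline M_g$, so that $\fM$ is the stack
of maps from nodal curves of genus $g$ to $\cX$. In both cases the
unobstructed locus is smooth. We call one of its components
\empha{free} if its general member has smooth source and its members
sweep out a dense subset of $\cX$.

\begin{lemma}\label{lemfree}
$(\mathrm i)$ Every point of $\fM$ lies in a free component after
suitable teeth are attached.

$(\mathrm{ii})$ The points obtained by attaching one tooth to the
members of a free component $V$ lie in a single free component
$\tau V$.

$(\mathrm{iii})$ If two free components $V,V'$ lie in the same
connected component of $\fM$, then $\tau^mV=\tau^mV'$ for large $m$.
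\end{lemma}
\begin{proof}
(i) Fix a smooth point $c$ outside $D$. Choose teeth whose classes span
$H^1(f^*T(-c))$, even when any one of them is omitted. Then every node
can be smoothed, and $f(c)$ moves freely.

(ii) The space of triples (member of $V$, smooth point outside $D$,
tooth) is smooth over the irreducible space of pairs. The latter
dominates $\cX$, so the generic fiber is geometrically irreducible. The
triples thus form an irreducible family. A general member of $V$ has
$H^1(f^*T)=0$, so the new node can be smoothed.

(iii) If $x$ with $m$ teeth lies in the free component $V$, assign to
$x$ the element $\tau^{-m}V$ of the direct limit along $\tau$. As in
Lemma~\ref{lemext}, this is well defined and locally constant.
\end{proof}

A tree $\gamma$ defines an operator $t_\gamma$ on $\pi_0(\fM)$: join a
point of the bubbled section by a bridge to a point of a deformation of
$\gamma$ in the same fiber. All the choices form a connected family, so
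$t_\gamma$ is well defined, and it depends only on the connected
component of $\gamma$ in the stack of trees. These operators commute.
For constant $\gamma$ we get the operator $\tau$ that attaches a tooth.
Using bridges with coinciding ends, we find
\begin{equation}\label{eqt}
t_\gamma[x]=\tau[x\cup\gamma],\qquad
t_\gamma t_{\gamma'}=\tau\,t_{\gamma\cup\gamma'}
\end{equation}
whenever $\gamma$ meets $x$, respectively $\gamma'$. This paragraph
also applies to maps from nodal curves of genus $0$ or $1$.

\section{Sections over an Algebraically Closed Field}

In this section $k$ is algebraically closed, $U\subseteq C$ is open and
$S=C\setminus U$. A \empha{model} is a smooth separated morphism
$\cY\to C$ of finite type that equals $\cX$ over $U$ and has points
over the completed local rings $\sO_v$, $v\in S$. It need not be
proper.

\subsection{Local models}

\begin{lemma}\label{lemmodel}
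Let $O$ be a noetherian normal domain, $P\ne0$ an element of its
Jacobson radical, and $\widehat O$ the $P$-adic completion. Let
$X'=\Spec O[1/P][y,w]/(G)$, where $y,w,G$ are tuples and
$\partial G/\partial w$ is a square matrix, invertible on $X'$. Let
$f\in X'(\widehat O[1/P])$.

For large $N$ there is a smooth affine $O$-scheme $V_N$ such that
$V_N[1/P]=X'$, $V_N/P$ is an affine space, $f\in V_N(\widehat O)$, and:

$(\mathrm i)$ for each function $h$ on $X'$ there is $a$, independent
of $N$, with $h\equiv h(f)\bmod P^{N-a}$ on $V_N\otimes\widehat O$;

$(\mathrm{ii})$ if $X'$ is open in a separated $O$-scheme $Z$ of finite
type, and $f$ extends to $Z$ at a prime $\mathfrak p\ni P$, then for
large $N$ the map $V_N\dashrightarrow Z$ is defined along the fiber
over $\mathfrak p$.
\end{lemma}
\begin{proof}
Choose $(y^0,w^0)$ with entries in $O[1/P]$, close to $f$ in terms of
$N$. Let $G_y,G_w$ be the derivatives there. The matrix $G_w$ is
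invertible over $O[1/P]$, with denominators bounded independently of
$N$. Substitute
\[
y=y^0+P^Ny',\qquad w=w^0+P^N(w'-G_w^{-1}G_y\,y').
\]
By Taylor's formula, $P^{-N}G_w^{-1}G$ has coefficients in $O$ and is
congruent to $w'$ modulo $P$. These equations define $V_N$, and (i) is
clear.

For (ii), let $Z_0$ be an affine neighborhood of $f(\mathfrak p)$.
Choose equations $h_j$ of $X'\setminus Z_0$ such that $hh_j$ is regular
on $X'$ for each $h$ in a finite set of generators of $\sO(Z_0)$. There
is a relation $\sum a_jh_j(f)=P^m$ with $a_j$ in the $P$-adic
completion of $O_{\mathfrak p}$. By (i), for large $N$ we have
$\sum a_jh_j\equiv P^m$ and $\sum a_jhh_j\equiv P^mh(f)$ modulo
$P^{m+1}$. So $h$ is regular along the fiber.
\end{proof}

Every point of $X$ has a neighborhood of the form $X'$. Given points
$x_v\in X(K_v)$ for $v\in S$, we apply the lemma to the local rings of
$C$ and glue to $\cX$. This gives models whose sets of $\sO_v$-points
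are arbitrarily small neighborhoods of the $x_v$. We say that they are
\empha{centered} at $(x_v)$. A fine enough one maps to any given model
containing the $x_v$. The construction works over any constant field.

\subsection{Spectral curves}

Fix a model $\cY$. For a line bundle $L$ on $C$ and $m\ge1$, a point of
$\bA=\bigoplus_{i=1}^mH^0(C,L^i)$ defines the \empha{spectral curve}
\[
\lambda^m+a_1\lambda^{m-1}+\dots+a_m=0
\]
in the total space of $L$. Let $\deg L$ be large. These curves are then
connected, and the general one is smooth. Let $\cC\to\bA^\circ$ be the
family of those that are nodal and \'etale over $S$. We fix a point
$a^\sharp\in\bA^\circ$ whose curve is a union of $m$ sections of $L$,
and call one of them $C_1$. Let $\Omega$ be an algebraic closure of
$k(\bA)$, and $\Gamma_\Omega$ the geometric generic curve.

We apply \S\ref{secbub} to the pull-back of $\cY$, with $D$ the
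preimage of $S$. For a section $\sigma$ of $\cY$, we write $\sigma^*$
for its pull-back to any curve over $C$.

\begin{lemma}\label{lemspec}
Let $\Gamma_0\to C$ be a separable cover of degree $m$ by a smooth
connected curve, \'etale over $S$, and let $\Sigma\subseteq C$ be
finite. If $\deg L$ is large, $\Gamma_0$ is the normalization of a
member $\Gamma$ of $\cC\to\bA^\circ$ with no node over $\Sigma$.
\end{lemma}
\begin{proof}
Enlarge $\Sigma$ to contain $S$ and the branch points. The sections of
the pull-back of $L$ to $\Gamma_0$ surject onto all subschemes of
length at most $4$. A general section separates the points over
$\Sigma$ and gives an immersion there. Elsewhere the cover is \'etale.
A tangency of two sheets, or a meeting of three, imposes two conditions
and depends on one parameter, so it does not occur.
\end{proof}

\begin{lemma}\label{lemlift}
For each member $\Gamma$ of $\cC\to\bA^\circ$ there is a map from
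equivalence classes of bubbled sections over $\Gamma$ to equivalence
classes of sections over $\Gamma_\Omega$, sending $\sigma^*$ to
$\sigma^*$.
\end{lemma}
\begin{proof}
Embed the strict henselization of $\bA^\circ$ at $\Gamma$ in $\Omega$.
At an unobstructed point $x$ over $\Gamma$, the map $\fM\to\bA^\circ$
is flat with geometrically reduced fibers, hence locally $0$-acyclic
(\cite{SGA}, XV.4.1). So $x$ determines a connected component of
$\fM_\Omega$, which is locally constant in $x$. A movable tree deforms
with $x$, so attaching it does not change the equivalence class of that
component. Apply Lemma~\ref{lemext}. Finally $\sigma^*$ extends over
$\bA^\circ$, and teeth attached to it extend over the strict
henselization.
\end{proof}

\subsection{Descent to the base curve}\label{secdesc}

Let $M$ be a normal variety over $k$ with a morphism to $\bA^\circ$,
and let $g:\cC_M\dashrightarrow\cY$ be a rational map over $C$. Assume
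that $g$ is defined at the generic points of all fibers, and at the
points over $S$ of the generic fiber. Let $Z\subseteq M$ be the fiber
over $a^\sharp$. For $z\in Z(k)$, the restriction of $g$ to
$C_1\times z$ is a point $\sigma_z\in X(K)$. It need not be a section
of $\cY$, since $g$ may be undefined above $S$. The next lemma corrects
this.

\begin{lemma}\label{lempatch}
There is a locally constant map $c_M$ from $Z(k)$ to the set of
equivalence classes of sections of $\cY$, with the following
properties.

$(\mathrm i)$ Let $\varphi:M'\to M$ be a morphism of normal varieties
such that $g$ is defined above $S$ over the image $\xi$ of the generic
point of $M'$. Then $c_{M'}=c_M\circ\varphi$.

$(\mathrm{ii})$ If $g=\sigma^*$, then $c_M$ is the class of $\sigma$.
\end{lemma}
\begin{proof}
If $S$ is empty, take the class of $\sigma_z$. Assume that it is not.

\emph{Step 1.} Let $H$ be a normal variety with generic point $\eta$,
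and $D\subseteq C\times H$ a relative divisor containing $S\times H$.
Let $\cY'\to C\times H$ be smooth, separated and equal to $\cX$ outside
$D$. Assume that the natural rational map $\cY'\dashrightarrow\cY$ is
defined along the fibers over $S\times\eta$.

An unobstructed bubbled section of $\cY'$ lies on a unique irreducible
component of $\fM$, and this component dominates $H$. Its general
members, with their trees removed, form a family of sections of $\cY$.
Let $c$ be their class. Attaching a movable tree does not change it, so
$c$ extends to all of $\fM$ by Lemma~\ref{lemext}. It is then constant
on every family of sections of $\cY'$. By attaching teeth, we see that
every section $\sigma$ of a fiber $\cY'_h$ belongs to a family
dominating $H$. Therefore:

(a) $c(\sigma)$ is the class of the general member of any such family;

(b) if $\cY'\dashrightarrow\cY$ is defined at the points $\sigma(S)$,
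then $c(\sigma)$ is the class of $\sigma$;

(c) if $(D'',\cY'')$ is a second such pair and
$\cY'\dashrightarrow\cY''$ is defined at the points $\sigma(D''_h)$,
then both give the same value $c(\sigma)$.

\noindent Indeed, in (b) and (c), a dominating family through $\sigma$
becomes, after shrinking, a family of sections of $\cY$ or of $\cY''$.

\emph{Step 2.} Let $z\in Z(k)$ and let $H$ be an \'etale neighborhood
of $z$ in $M$. Call $\cY'$ as in Step~1 \emph{adapted} at $z$ if
$\sigma_z$ is a section of $\cY'_z$ and $g$ lifts to $\cY'$ at the
points of $C_1\times z$ over $S$. We construct such a $\cY'$.

Let $R=\sO^h_{M,z}$, let $O$ be the semilocal ring of $C_R$ at
$S\times z$, and let $O^h$ be its henselization. The map
$\cC_M\to C\times M$ is \'etale at the points of $C_1\times z$ over
$S$, so $g$ induces a rational map from $\Spec O^h$ to $X$. Choose a
neighborhood $X'\subseteq X$ of $\sigma_z$ of the form used in
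Lemma~\ref{lemmodel}. Then $g$ gives a point $f\in X'(O^h[1/P])$ for
some $P\in O^h$ that vanishes on $S$ but on no component of the closed
fiber. As $R$ is henselian, $O^h/P$ is finite and flat over $R$, so it
defines a relative divisor $D\subseteq C_R$. Up to a unit we may thus
take $P\in O$.

Glue the scheme $V_N$ of Lemma~\ref{lemmodel} to $\cX$ outside $D$, and
spread out over some $H$. For large $N$, Lemma~\ref{lemmodel}~(ii)
shows that the result $\cY'$ satisfies the assumption of Step~1. The
map $g$ lifts to it along $D$, because its coordinates lie in
$O^h[1/P]\cap\widehat O=O^h$. So $\cY'$ is adapted, and we put
$c_M(z)=c(\sigma_z)$.

Any two adapted choices give the same value. Indeed, after shrinking
$H$ in the \'etale topology, we may drop the connected components of
$D$ that miss $S\times z$, replacing $\cY'$ by $\cX$ there. By (c) the
value is unchanged. Now take $P$ vanishing on both remaining divisors.
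For large $N$, Lemma~\ref{lemmodel}~(ii) shows that $V_N$ maps to both
choices above $S\times z$, and (c) applies again.

\emph{Step 3.} The $\cY'$ just constructed is adapted at all points
$z'\in Z$ near $z$. On each irreducible component of $Z$ through $z$,
the $\sigma_{z'}$ form a family of its sections. So $c_M$ is locally
constant.

For (i), choose $N$ so large that $\cY'\dashrightarrow\cY$ is also
defined along the fibers over $S\times\xi$, for each point of $\Spec R$
above $\xi$. The pull-back of $\cY'$ to $M'$ is then adapted. A family
through $\sigma_z$ dominating $M'$ is in particular a family of
sections of $\cY'$, so $c$ is constant on it. By (b), this constant is
the class of its general member, which is the value of $c_{M'}$. For
(ii), apply (a) to the constant family $\sigma$.
\end{proof}

\begin{prop}\label{propdesc}
There is a map $\rho$ from equivalence classes of sections over
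$\Gamma_\Omega$ to equivalence classes of sections of $\cY$, with
$\rho(\sigma^*)=\sigma$.
\end{prop}
\begin{proof}
On the normalizations $H$ of $\bA^\circ$ in the finite subextensions of
$\Omega/k(\bA)$, choose compatible points $b_H$ above $a^\sharp$.

Consider a family of sections over $\Gamma_\Omega$ parametrized by $V$,
which is a point or a smooth connected curve over $\Omega$. The family
and the smooth completion $\overline V$ are defined over some $k(H)$.
Choose a normal variety $M$, projective over $H$, with generic fiber
$\overline V$. Take the graphs of the sections in a projective closure
of $\cX$ over $C$. Modifying $M$ away from its generic fiber, we may
assume that they define a morphism from $M$ to the Hilbert scheme. The
closure of the total graph is then quasi-finite over the generic points
of the fibers of $\cC_M\to M$. By Zariski's main theorem, the rational
map $g$ is defined at those points. So Lemma~\ref{lempatch} applies.

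The fiber of $M$ over $b_H$ is nonempty and connected. Let $\rho(V)$ be
the value of $c_M$ on it. By Lemma~\ref{lempatch}~(i), $\rho(V)$ does
not depend on $H$ or $M$, and $\rho(u)=\rho(V)$ for every
$u\in V(\Omega)$. Hence $\rho$ is constant on equivalence classes. The
last assertion is Lemma~\ref{lempatch}~(ii).
\end{proof}

\subsection{Existence and equivalence of sections}

We need a theorem of Moret-Bailly (\cite{MB}, Th\'eor\`eme~1.3). Let
$V$ be a smooth variety over a global field $K$, and let
$V_v\subseteq V(K_v)$ be nonempty open sets for $v$ in a finite set
$S$. Then $V$ has a point over a finite separable extension, totally
split at $S$, all of whose conjugates in $V(K_v)$ lie in $V_v$. The
same holds for $K=\overline{\bF}_p(C)$. Indeed, each $V_v$ contains a
point over the henselization, so the data descend to a finite constant
field. For $S=\emptyset$ the statement is true over any field.

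\begin{thm}\label{thmgeo}
Assume that $k=\overline{\bF}_p$ or that $S=\emptyset$. Let $\cY$ be a
model.

$(\mathrm i)$ $\cY$ has a section.

$(\mathrm{ii})$ Let $x_v\in\cY(\sO_v)\cap X^\circ(K_v)$ for $v\in S$.
There are neighborhoods $\sU_v\subseteq\cY(\sO_v)$ of the $x_v$ such
that any two sections lying in every $\sU_v$ are equivalent as sections
of $\cY$.
\end{thm}
\begin{proof}
(i) Moret-Bailly's theorem gives a separable cover $\Gamma_0\to C$,
\'etale over $S$, and a $C$-morphism $\Gamma_0\to\cY$. Take $\Gamma$ as
in Lemma~\ref{lemspec}. Joining the two preimages of each node by a
bridge gives a bubbled section over $\Gamma$. Apply Lemma~\ref{lemlift}
and Proposition~\ref{propdesc}.

(ii) Let $W_v\subseteq W(K_v)$ be the open set of maps whose
restriction to $\bA^1$ extends to a morphism $\bA^1_{\sO_v}\to\cY$. By
Lemma~\ref{lemW}~(iii) there is $\phi_v\in W(K_v)$ with
$\phi_v(0)=x_v$. After rescaling the parameter, $\phi_v\in W_v$. Since
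$(\ev_0,\ev_1)$ is smooth, the image of $W_v$ contains a neighborhood
$\sU_v\times\sU_v'$ of $(x_v,\phi_v(1))$. We may take
$\sU_v=\cY_1(\sO_v)$ and $\sU'_v=\cY_2(\sO_v)$ for models $\cY_1,\cY_2$
mapping to $\cY$. By (i), $\cY_2$ has a section $\sigma'$. It suffices
to show that every section $\sigma$ of $\cY_1$ is equivalent to
$\sigma'$ in $\cY$.

By Lemma~\ref{lemfree}~(i), the sections of $\cY_1$ equivalent to
$\sigma$ are Zariski dense in $X$, and likewise for $\sigma'$. So we
may assume that the fiber of $W$ over $(\sigma,\sigma')$ is
geometrically irreducible. It is smooth and meets each $W_v$.
Moret-Bailly's theorem gives a separable cover $\Gamma_0\to C$, \'etale
over $S$, and a family of sections
\[
\Phi:\Gamma_0\times\bA^1\dashrightarrow\cY,\qquad
\Phi(-,0)=\sigma^*,\quad\Phi(-,1)=\sigma'^*.
\]
The map $\Phi$ is defined above $S$, and is undefined at only finitely
many points. Choose $\Gamma$ as in Lemma~\ref{lemspec}, with $\Sigma$
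containing their images in $C$.

Over a connected finite cover $V$ of $\bA^1$, we get a family of
bubbled sections over $\Gamma_0$ with no trees at the preimages of the
nodes. Let $V'\to V$ parametrize the choices of a bridge between the
two preimages of each node. This map is proper with nonempty connected
fibers, so $V'$ is a connected family of bubbled sections over
$\Gamma$. Above $0$ it contains $\sigma^*$ with some trees at smooth
points and with a tooth at each node. These teeth can be moved off the
nodes, so this member is equivalent to $\sigma^*$. The same holds for
$\sigma'^*$ above $1$.

Thus $\sigma^*\sim\sigma'^*$ over $\Gamma$, and hence over
$\Gamma_\Omega$ by Lemma~\ref{lemlift}. Proposition~\ref{propdesc}
gives $\sigma\sim\sigma'$.
\end{proof}

\subsection{Trees and algebraic equivalence}

\begin{prop}\label{propalg}
Let $Y$ be a smooth projective SRC variety of positive dimension over
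an algebraically closed field. Let $\chi$ be a function from trees in
$Y$ to an abelian group, constant in connected families and additive on
unions. Then $\chi$ is induced by a unique homomorphism on $B_1(Y)$.
\end{prop}
\begin{proof}
Call a map from a connected nodal curve \emph{rational} if all
components of the curve are rational. Extend $\chi$ to such maps by
summing over the normalized components. It is constant in connected
families of rational maps, as one sees over a curve by normalizing the
persistent nodes. Give $t_\gamma$ the weight $\chi(\gamma)+\chi(w)$,
where $w$ is a tooth, and extend this additively to a weight $|t|$ on
products $t$ of these operators. If $z$ is rational, then $t[z]$
contains a rational map of value $\chi(z)+|t|$.

Theorem~\ref{thmgeo} with $S=\emptyset$ shows that a map from a smooth
curve to $Y$ is equivalent to a constant one. By \eqref{eqt}, we get
\begin{equation}\label{eqconst}
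t[f]=t'[\text{constant map}]
\end{equation}
for some $t,t'$. By Lemma~\ref{lemfree}~(i), this also holds for maps
$f$ from nodal curves of genus $g\ge2$. The right side contains a
rational map.

{\bf Claim.} Rational maps $z,z'$ of genus $g\ge2$ in the same
connected component have the same value.

By \eqref{eqconst}, we may assume that the component also contains a
constant map from a smooth curve with trees attached, say $x$. After
adding the same number of teeth to $x,z,z'$, Lemma~\ref{lemfree} puts
all three in one free component $V$. Keep the trees of $x$, and vary
the smooth curve and the points of attachment. A dense open part of
this family lies in $V$, and it has geometrically irreducible generic
fiber over $M_g$. Hence so does $V$. The closure of the image of $V$ in
the space of stable maps therefore has connected fibers over
$\overline M_g$. The fiber through $z$ consists of rational maps. It
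contains a limit of the above family, that is, a constant map with the
trees of $x$ attached. So $\chi(z)$ is the sum of the values of these
trees, and so is $\chi(z')$. This proves the claim.

For $f$ of genus at least $2$, write $t[f]=[z]$ with $z$ rational, and
put $\chi(f)=\chi(z)-|t|$. By the claim this is well defined, and it is
constant in connected families. In lower genus, first attach a
contracted curve of genus $2$.

Let $f_i$ be the normalized components of $f$, and write
$t_i[f_i]=[z_i]$ with $z_i$ rational. Join members of the components
$[f_i]$ by bridges, following the dual graph of $f$. The resulting maps
form a connected family, which contains $f$ with a tooth at each node.
Applying $\prod t_i$, we reach the $z_i$ joined by bridges. Hence
$\chi(f)=\sum(\chi(z_i)-|t_i|)$. The same formula applied to $f_i$
gives $\chi(f)=\sum\chi(f_i)$.

Next let $\pi:\Gamma'\to\Gamma$ be a map of degree $m$ between smooth
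projective curves, and let $f:\Gamma\to Y$. The extension of function
fields is simple, even if inseparable, so $\Gamma'$ is birational to a
spectral curve over $\Gamma$. Join it by a line to a union of $m$
distinct sections, and apply semistable reduction. Constant maps have
value $0$, so $\chi(f\circ\pi)=m\chi(f)$.

Thus $\chi(f)$ depends only on the image cycle, and is additive in it.
By semistable reduction, algebraic equivalence is generated by families
of maps from nodal curves. So $\chi$ factors through $B_1(Y)$. It is
unique because trees generate $B_1(Y)$, by \eqref{eqconst}.
\end{proof}

\section{Proofs of Results over Large Fields}

We return to Problem~\ref{prob}. Choose $U\ne C$, $\cX$ and $\cW$ over
$k$, so that the classes $\alpha_i$ of Lemma~\ref{lemalpha} extend to
$\cX$. Let $A_i\in\Br(\cX)$ be their images. The set $S=C\setminus U$
may be enlarged at will. In the next proposition $k$ may be finite.

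\begin{prop}\label{propmain}
Let $x_v\in X(K_v)$ for $v\in S$, and let $j\ge1$. Suppose that for
each $i$ there is $a_i\in\Br(U)$ with $A_i(x_v)=a_i$ in $\Br(K_v)$ for
all $v\in S$.

Then, over a finite extension $k'/k$ of $p$-power degree, there is a
geometrically irreducible variety of sections that agree with the $x_v$
to order $j$. If $p\nmid N(X)$, one can take $k'=k$.
\end{prop}
\begin{proof}
\emph{Step 1: a model carrying the $\alpha_i$.} Replace $n$ by a
multiple that kills the $a_i$, and subtract from $\alpha_i$ a lift of
$a_i$ to $H^2(U,\mu_n)$. Degrees on curves in fibers are unchanged, and
now $A_i(x_v)=0$. So $A_i$ vanishes on an \'etale neighborhood of $x_v$
in $X_{K_v}$. By Hensel's lemma, it vanishes at all points within a
fixed distance of $x_v$, over any complete extension of $K_v$. We may
therefore move $x_v$ slightly, into $X^\circ$.

Let $\cY$ be a fine enough model over $k$ centered at $(x_v)$. Its
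sections agree with the $x_v$ to order $j$. Moreover $A_i$ vanishes
over the completion of $K(X)$ at the generic point of each fiber
$\cY_v$, $v\in S$. So $A_i$ is unramified there, since a maximal order
becomes a matrix algebra after completion. By purity (\cite{Ce}), $A_i$
extends to $\cY$. Line bundles also extend, so the Kummer sequence
shows that $\alpha_i$ extends to $H^2(\cY,\mu_n)$.

\emph{Step 2: the action of $B$.} Let $\fM$ be the stack of bubbled
sections of $\cY_{\overline k}$. Let $\Pi$ be the set obtained from
$\pi_0(\fM)$ by inverting all the operators $t_\gamma$. The group
$G=\mathrm{Gal}(\overline k/k)$ acts continuously on $\Pi$; let $F$ be
a topological generator. By \eqref{eqt}, the permutations
$\chi(\gamma)=\tau^{-1}t_\gamma$ are multiplicative on unions of trees.
Proposition~\ref{propalg}, applied to $\overline X$, extends them to an
action $\chi$ of $B$ on $\Pi$. As $\cW$ is defined over $k$, this
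action is compatible with $\fg\to G$.

A tree $\gamma$ in a closed fiber deforms to the generic fiber after
teeth are added. So $\chi(\gamma)\in\chi(B)$ for every tree, and
equivalent sections lie in the same $B$-orbit. The degree of
$\alpha_i$, or of a line bundle on $\cY$, is a $G$-invariant function
on $\pi_0(\fM)$. It extends to $\Pi$, and $\chi(\beta)$ adds to it the
degree on $\beta$.

\emph{Step 3: a fixed point.} Choose a model $\cY_1$ over $k$ centered
at $(x_v)$, so fine that over $\overline k$ its local points lie in the
neighborhoods of Theorem~\ref{thmgeo}~(ii). By
Theorem~\ref{thmgeo}~(i) it has a section $\sigma$ over $\overline k$.
Then $F\sigma$ is another one, and the two are equivalent in $\cY$.
Thus
\[
F[\sigma]=\chi(\beta)[\sigma]\qquad\text{for some }\beta\in B.
\]
Comparing degrees, we see that $\beta$ is orthogonal to $\Pic(X)$ and
to all $\alpha_i$. By Lemma~\ref{lemalpha}, its image in $B_\fg$ has
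$p$-power order, and is zero if $p\nmid N(X)$.

The $B$-orbit of $[\sigma]$ is stable under $G$. It is a torsor under a
quotient $Q$ of $B$, on which $\fg$ acts through $G$. The group
$H^1(G,Q)$ embeds in $Q/(F-1)Q$, a quotient of $B_\fg$, and the class
of the torsor is the image of $\beta$. So this class has $p$-power
order. It vanishes on the prime-to-$p$ part of $G$, hence over a finite
extension $k'$ of $p$-power degree. If $p\nmid N(X)$, it is already
zero. Replacing $k$ by $k'$, we obtain a point of $\Pi$ fixed by $G$.

Each operator $t_\gamma$ has finitely many conjugates. Multiplying by a
suitable invariant product of operators, we obtain a $G$-stable
connected component of $\fM$. After applying a power of $\tau$, it
contains a free component $V$. By Lemma~\ref{lemfree}~(iii),
$\tau^mV=\tau^mFV=F\tau^mV$ for large $m$. The members of $\tau^mV$
with smooth source thus form an irreducible $G$-stable open subset of
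the space of sections of $\cY_{\overline k}$. It descends to $k$, and a
dense open subscheme of it is the required variety.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm1}$]
Let $(x_v)\in X(\mathbf A)^{\Br}$, and enlarge $S$ to contain the
places at which we want to approximate. By definition the classes
$A_i(x_v)$ come from some $a_i\in\Br(K)$. For $v\in U$ they lie in
$\Br(\sO_v)=0$, so $a_i\in\Br(U)$. Proposition~\ref{propmain} applies,
with $k'=k$ under either hypothesis. By the Lang--Weil estimate
\cite{LW}, a geometrically irreducible variety over an infinite
algebraic extension of a finite field has a rational point.
\end{proof}

\section{Proofs of Results over Finite Fields}

\subsection{Points over constant extensions}

\begin{proof}[Proof of Theorem~$\ref{thm3}$]
Apply Proposition~\ref{propmain} as in the preceding proof, and put
$e=[k':k]$. By the Lang--Weil estimate, the variety of sections has a
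point over $\bF_{q^{em}}$ for all large $m$.
\end{proof}

\subsection{Zero-cycles}

\begin{lemma}\label{lemnear}
Let $Y$ be a smooth projective SRC variety over a nonarchimedean local
field $E$, and let $x\in Y(E)$. There is $j$ such that, for every
finite unramified extension $E'/E$, each point of $Y(E')$ that agrees
with $x$ to order $j$ is rationally equivalent to $x$ over $E'$.
\end{lemma}
\begin{proof}
By \cite{Kol2}, Theorem~1.4, there is a very free map $\phi$ over $E$
with $\phi(0)=x$. After composing with $u\mapsto u(u-1)$, also
$\phi(1)=x$. On the scheme of maps sending $0$ to $x$, evaluation at
$1$ is smooth at $\phi$. Hensel's lemma gives the result, with $j$
independent of $E'$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm2}$]
Let $U$, $S$ and $A_i$ be as in \S4. For $v\in U$ the fiber $\cX_v$ is
smooth and SRC, so $A_0(X_{K_v})=0$ by Koll\'ar and Szab\'o (\cite{KS},
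Theorem~5). Orthogonality to $\Br(K)$ shows that all $z_v$ have the
same degree $\delta$. So it is enough to find $z$ with $z=ez_v$ for $v$
in the nonempty set $S$.

Let $y$ be a separable closed point of $X$, of degree $d$, and let $N'$
be as in Lemma~\ref{lemBS}. For any zero-cycle $c$ on $X_{K_v}$ we have
\begin{equation}\label{eqN}
N'd\,c=N'\deg(c)\,y .
\end{equation}
Every zero-cycle class is represented by separable points: put a closed
point on a geometrically reduced curve regular at that point, and apply
Bertini's theorem there. By \eqref{eqN}, we may replace $-c$ by
$(N'd-1)c$ up to a multiple of $y$. After adding one large multiple of
$y$ to all the $z_v$, we may therefore assume that $z_v$ is effective
with separable support for $v\in S$. It is then the push-forward of a
point of $X(L_v)$, where $L_v$ is an \'etale $K_v$-algebra of degree
$\delta$.

By weak approximation on polynomials and Krasner's lemma, there is a
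separable field extension $L/K$ of degree $\delta$ with
$L\otimes K_v\cong L_v$ for $v\in S$. We may require it to be totally
ramified at an auxiliary place unramified in $K'$, so that it is
linearly disjoint from $K'$. We get points $x_w\in X(L_w)$ for the
places $w$ above $S$. As $A_i$ pairs trivially with $z_v$ for $v\in U$,
\[
\sum_{w\mid S}\mathrm{inv}_wA_i(x_w)
=\sum_{\text{all }v}\mathrm{inv}_v\langle A_i,z_v\rangle=0 .
\]
By class field theory, the $A_i(x_w)$ come from a Brauer class of $L$
unramified outside $S$.

The proof of Proposition~\ref{propmain} used about the $\alpha_i$ only
the conclusion of Lemma~\ref{lemalpha}, which holds over $L$. So the
proposition applies to $X_L$ with the same classes. There is thus a
power $e$ of $p$, equal to $1$ if $p\nmid N(X)$, such that for all
large $m$ there is a point $x$ over the constant extension of $L$ of
degree $em$, as close to the $x_w$ as Lemma~\ref{lemnear} requires. Its
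push-forward $z'\in\CH_0(X)$ satisfies $z'=em\,z_v$ for $v\in S$. Take
$m=1+N'ds$ with $s$ large. By \eqref{eqN}, the class
\[
z=z'-esN'\delta\,y
\]
equals $ez_v$ for all $v\in S$.
\end{proof}

\end{document}
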